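\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fP}{\mathfrak{P}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{eg}{Example}

\title{Ceresa classes of modular curves and analytic rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

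\begin{document}

\begin{abstract}
The Ceresa cycle of a modular curve has a component for each triple of weight $2$ newforms. We study the components of type $(g,g^*,f)$, whose triple product $L$-function contains that of $f$ as a factor. We prove that if $f$ has analytic rank at least $2$, then all their $\ell$-adic Abel--Jacobi classes vanish, for every $g$, every level and every $\ell$. This is predicted by the conjectures of Gross--Kudla and Beilinson--Bloch. Conversely, if $f$ has analytic rank at most $1$, then the class is non-zero for many $g$, and in rank $0$ the cycle is non-trivial modulo algebraic equivalence. The proofs express the shadows of Hecke correspondences composed with Frobenius as reductions of Heegner points.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
Let $C$ be a smooth, projective, geometrically connected curve over $\Q$, embedded in its Jacobian by means of a rational point. Two homologically trivial $1$-cycles are attached to $C$: the \textit{Ceresa cycle} $[C]-[-1]^*[C]$ on the Jacobian, and the \textit{Gross--Kudla--Schoen cycle} $\Gamma$ on $C^3$. One is torsion if and only if the other is \cite{Zha}.

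For large families of modular curves, Kerr--Li--Qiu--Yang \cite{KLQY} and Lupoian--Rawson \cite{LR} showed that these cycles have infinite order. They intersect $\Gamma$ with Hecke correspondences to obtain points on the Jacobian, called \textit{shadows}. A finer question is which Hecke components of $\Gamma$ are non-zero. By the Gross--Kudla conjecture \cite{GK,YZZ2} and the conjectured non-degeneracy of the Beilinson--Bloch height, a component should vanish whenever the central derivative of its triple product $L$-function does. Lupoian and Rawson confirm this correspondence for triples with a repeated form at seven prime levels.

\subsection{Main Results}
Let $f$ be a newform of weight $2$ for $\Gamma_0(N)$, and let $r(f)=\operatorname{ord}_{s=1}L(f,s)$ be its analytic rank. Let $g$ be a newform of weight $2$ with any level and character, and let $g^*$ be its dual. The Galois representation of the triple $(g,g^*,f)$ is
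\begin{equation}\label{decomp}
\End(V_g)\otimes V_f=V_f\oplus(\ad V_g\otimes V_f),
\end{equation}
where $\ad$ denotes endomorphisms of trace zero. Its $L$-function factors accordingly. On a given modular curve, with a cusp as base point, we write $\kappa_{g,f}$ for the $(g,g^*,f)$-component of the $\ell$-adic Abel--Jacobi class of $\Gamma$ (Definition \ref{defkappa}). Our first result is the vanishing predicted by a multiple zero of the first factor.

\begin{theorem}\label{THM1}
Suppose that $r(f)\ge2$. Then $\kappa_{g,f}=0$ on $X_1(M)$ for every $M\ge5$, every newform $g$ and every prime $\ell$.
\end{theorem}

The same follows for $X_0(M)$ by pushing forward. Shadows of Hecke correspondences over $\Q$ see only the summand $V_f$ of \eqref{decomp}. The content of the theorem lies in the six-dimensional summand, where the class does not in general come from a point on an abelian variety. There, even a proof that the height of the cycle is zero would not imply that the class is zero.

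\begin{eg}
Let $E$ and $E'$ be elliptic curves over $\Q$, with $E(\Q)$ of rank at least $2$. By Gross--Zagier and Kolyvagin, $E$ has analytic rank at least $2$. So the image of $\Gamma$ in $E'\times E'\times E$, under any three modular parametrisations, has torsion $\ell$-adic Abel--Jacobi class for all $\ell$. If $E$ has conductor $389$ and $E'$ has conductor $11$, then all finite local root numbers of the triple product are $+1$, and $\ad V_g\otimes V_f$ has sign $-1$. Thus no sign forces the vanishing, and the relevant Selmer group is expected to be non-zero.
\end{eg}

Our second result shows that the hypothesis is sharp.

\begin{theorem}\label{THM2}
Suppose that $r(f)\le1$, and let $\ell$ be any prime. For every $\varepsilon>0$ there is a constant $c>0$ with the following property. For all primes $M$ outside a set of density at most $\varepsilon$, there are at least $cM$ newforms $g$ for $\Gamma_1(M)$ such that $\kappa_{g,f}\ne0$ on $X_1(NM)$.
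\end{theorem}

\begin{corollary}
Fix a prime $\ell$. A newform $f$ has analytic rank at most $1$ if and only if $\kappa_{g,f}\neq0$ for some $g$ on some $X_1(M)$.
\end{corollary}

As observed in \cite{LR}, Hecke shadows give no information in rank $0$. In that case the classes of Theorem \ref{THM2} lie in the second summand of \eqref{decomp}, which gives more.

\begin{theorem}\label{THM3}
Suppose that $L(f,1)\neq0$. For each $g$ given by Theorem \ref{THM2}, the $(g,g^*,f)$-component of $\Gamma$ is non-zero in the Griffiths group of $X_1(NM)^3$ tensored with $\Qbar$.
\end{theorem}

Theorems \ref{THM1} and \ref{THM2} come from one identity (Proposition \ref{fixed}). Modulo $p$, the shadow of a Hecke correspondence composed with Frobenius is a sum of reductions of CM divisors, each rational over its own imaginary quadratic field $K$. The $L$-function of $f$ over every $K$ is divisible by $L(f,s)$. If $r(f)\ge2$, the Gross--Zagier formula therefore kills the $f$-parts of all these divisors at once. As $p$ varies, the Frobenius elements span $\End(V_g)$, and we show that their shadows determine the whole class. If $r(f)\le1$, we instead use level structure at $M$ to isolate one Heegner point of infinite order.

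\subsection{Future Directions}

\subsubsection{Rational equivalence}
Theorem \ref{THM1} concerns $\ell$-adic classes. We do not prove that the cycles vanish in the Chow group. They are explicit test cases for the conjectured injectivity of the Abel--Jacobi map over number fields.

\subsubsection{The degree six factor}
The class $\kappa_{g,f}$ should also vanish when the $L$-function of $\ad V_g\otimes V_f$ has a multiple zero. Our method says nothing about this.

\subsubsection{Shimura curves}
The form of the Gross--Zagier formula that we use holds over totally real fields. We expect Theorem \ref{THM1} to extend to quaternionic Shimura curves.

\subsection{Related Works}
Frobenius correspondences were used to test cycles by Bloch \cite{Blo} and Buhler--Schoen--Top \cite{BST}. Ellenberg--Logan--Srinivasan \cite{ELS} proved that Frobenius shadows detect the diagonal class when the Galois image is open in $\mathrm{GSp}$. The Chebotarev argument in \S\ref{cheb}, including the perturbation of a Galois element, is adapted from theirs. Their hypothesis on the image fails for modular curves of genus at least $2$.

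Shadows of Hecke correspondences are the Chow--Heegner points of Darmon--Rotger--Sols \cite{DRS}. Their expression through CM points is used in \cite{DLF,KLQY,LR}, and the idea of isolating a Heegner divisor by a choice of level appears in \cite{KLQY}. The decomposition \eqref{decomp} underlies the Artin formalism for $p$-adic triple product $L$-functions in \cite{BCPV,BS}, where diagonal cycles and Heegner points are compared through Chow--Heegner points. Qiu \cite{Qiu} formulates conjectures on the cycle of type $(g,g^*,f)$ when $f$ has sign $-1$. Wang \cite{Wan} studies Selmer groups using reciprocity laws for diagonal classes at level raising primes.

The earlier vanishing theorems known to us for the six-dimensional summand come from root numbers and symmetry \cite{Lil,QZ}, or from hyperellipticity \cite{Qiu}. Shnidman and Sweeting \cite{SS} prove non-vanishing of diagonal classes by a different method, using primes of bad reduction.

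\subsection{Notation and Conventions}
We fix a prime $\ell$ and embeddings of $\Qbar$ into $\mathbb{C}$ and $\Qbar_\ell$. All newforms have weight $2$, and Frobenius elements are arithmetic.
\begin{itemize}
\item $G_K$ : the absolute Galois group of a field $K$;
\item $\cO$ : the valuation ring of $\Qbar_\ell$;
\item $V_g$ : the two-dimensional $\Qbar_\ell$-representation of $G_\Q$ with Frobenius traces $a_p(g)$;
\item $A$ : the quotient of $J_0(N)$ attached to $f$;
\item $\Lambda$ : the $\cO$-span of the image of $T_\ell A$ under the projection $T_\ell A\otimes\Qbar_\ell\to V_f$;
\item $X=X(Q,M)$ : for coprime $Q\ge1$ and $M\ge5$, the complete modular curve over $\Q$ classifying triples $(E,C,P)$, with $C\subset E$ cyclic of order $Q$ and $P\in E$ of order $M$;
\item $e$ : a rational cusp of $X$;
\item $J$, $T$, $V$ : the Jacobian of $X$, its Tate module $T_\ell J$, and $T\otimes\Qbar_\ell$;
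\item $\rho$ : the action of $G_\Q$ on $T$, with $\rho_g$ denoting the action on $V_g$.
\end{itemize}
Thus $X(1,M)=X_1(M)$. For a homomorphism $\phi:J\to A$ over $\Q$, we also write $\phi$ for the induced maps $T\to T_\ell A$ and $V\to V_f$.

\subsection{Outline}
Section \ref{classes} defines the classes and relates them to shadows. Section \ref{background} collects the results we need on modular Jacobians. In Section \ref{fixedsec} we compute the fixed points of Hecke correspondences composed with Frobenius. Sections \ref{proof1}, \ref{proof2} and \ref{griff} prove Theorems \ref{THM1}, \ref{THM2} and \ref{THM3} respectively.

\section{Gross--Kudla--Schoen Classes and Frobenius Shadows}\label{classes}

\subsection{The Diagonal Class}
For non-empty $I\subset\{1,2,3\}$, let $\Delta_I\subset X^3$ be the curve on which the coordinates indexed by $I$ agree and the others equal $e$. Put
\[
\Gamma=\Delta_{123}-\Delta_{12}-\Delta_{13}-\Delta_{23}+\Delta_1+\Delta_2+\Delta_3 .
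\]
This cycle is homologically trivial, and its Abel--Jacobi class has coefficients in the K\"unneth summand $H^1(X_{\Qbar},\Z_\ell)^{\otimes3}(2)$; see \cite{GS} and \cite[\S2]{ELS}.

We identify $H^1(X_{\Qbar},\Z_\ell)^{\otimes2}(1)$ with $\End(T)$, so that the K\"unneth component of a correspondence $Z$ becomes $Z_*$. By Poincar\'e duality on the first two factors, the class of $\Gamma$ becomes
\[
\kappa\in H^1\bigl(\Q,\Hom(\End(T),T)\bigr).
\]
We fix a continuous cocycle $\sigma\mapsto\kappa_\sigma$ representing it, and extend each $\kappa_\sigma$ linearly to $\End(V)$.

Let $V=\bigoplus_gV[g]$ be the decomposition into $V_g$-isotypic parts. Write $V[g]=W_g\otimes V_g$, with $G_\Q$ acting trivially on $W_g$.

\begin{definition}\label{defkappa}
The class $\kappa_{g,f}$ is the image of $\kappa$ in $H^1\bigl(\Q,\Hom(\End(V[g]),V[f])\bigr)$.
\end{definition}

Since $V[g]^\vee(1)\cong V[g^*]$, this is the full $(g,g^*,f)$-isotypic component, including all oldforms. Its coefficient module is a direct sum of copies of \eqref{decomp}.

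\subsection{Shadow Points}
Let $Z$ be a correspondence on $X$, or on a good reduction of $X$, and let $\Fix(Z)$ be its fixed point divisor. The \textit{shadow} of $Z$ is the divisor class
\begin{equation}\label{shadow}
\Sh(Z)=\pr_{3,*}(\Gamma\cdot\pr_{12}^*Z)=\Fix(Z)-Z_*e-Z^*e+ne,
\end{equation}
where the integer $n$ makes the degree zero. Formula \eqref{shadow} and the next proposition are in \cite[\S2]{ELS}. The proposition expresses the compatibility of the Abel--Jacobi map with correspondences and with specialisation \cite[Proposition 1.9]{BST}.

\begin{proposition}\label{kummer}
With a suitable normalisation of the sign of $\kappa$, the following hold.
\begin{enumerate}
\item If $Z$ is defined over a number field $K$, then the Kummer class of $\Sh(Z)$ in $H^1(K,T)$ is represented by $\sigma\mapsto\kappa_\sigma(Z_*)$.
\item Let $\fP$ be a place of $\Qbar$ above $p\nmid\ell QM$, with Frobenius element $\sigma$. If $Z$ is a correspondence on $X_{\F_p}$, then the Kummer class of $\Sh(Z)$ in $H^1(\F_p,T)=T/(\sigma-1)T$ is the class of $\kappa_\sigma(Z_*)$.
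\end{enumerate}
\end{proposition}

In (2), the Frobenius morphism $\Fr$ of $X_{\F_p}$ satisfies $\Fr_*=\rho(\sigma)$.

\section{The Arithmetic of Modular Jacobians}\label{background}

\subsection{Hecke Correspondences}
Let $U\subset\mathrm{GL}_2(\widehat\Z)$ be the level subgroup of $X$. A non-cuspidal point of $X(\Qbar)$ is an elliptic curve $E$ with a $U$-orbit of bases $\eta$ of its adelic Tate module. A \textit{type of degree $m$} is a subset
\[
\Omega\subset\{h\in M_2(\widehat\Z):\det h\in m\widehat\Z^\times\}\quad\text{with}\quad U\Omega U=\Omega .
\]
An isogeny $\varphi$ from $x=(E,\eta)$ to $x'=(E',\eta')$ has \textit{type $\Omega$} if $\eta'^{-1}\varphi\eta\in\Omega$.

The triples $(x,x',\varphi)$ define a correspondence $Z_\Omega$ on $X$ over $\Z[1/QMm]$. It and its transpose take cusps to cusps, and away from the cusps the curve of triples is finite \'etale over both factors. We write $t_\Omega=(Z_\Omega)_*\in\End(J)$.

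For $p\nmid QMm$ we have $\Omega=\Omega^p\times\mathrm{GL}_2(\Z_p)$. An isogeny has \textit{type $\Omega$ away from $p$} if its matrix on prime-to-$p$ Tate modules lies in $\Omega^p$. This makes sense in characteristic $p$.

Every double coset of $U$ is a rational multiple of a type. The spaces $W_g$ are pairwise non-isomorphic simple modules for the Hecke algebra of $U$; see \cite[\S3.2]{YZZ}. Hence the $t_\Omega$ span $\prod_g\End(W_g)$ over $\Qbar_\ell$. By the isogeny decomposition of $J$, the homomorphisms $\phi:J\to A$ span $\Hom_{G_\Q}(V,V_f)$.

\subsection{Heegner Points}
The next statement follows from the case of the trivial character in \cite[Theorem 1.2]{YZZ}. That theorem expresses the N\'eron--Tate height of the point below as a multiple of the central derivative. It imposes no condition on the field, the order or the level.

\begin{theorem}[Gross--Zagier, Yuan--Zhang--Zhang]\label{YZZthm}
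Let $K$ be an imaginary quadratic field with character $\chi_K$. Let $x\in X(\Qbar)$ have CM by an order of $K$, and let $\phi:J\to A$ be a homomorphism over $\Q$. If $L(f,s)L(f\otimes\chi_K,s)$ vanishes to order at least $2$ at $s=1$, then $\phi(\operatorname{Tr}_{K(x)/K}(x-e))$ is torsion.
\end{theorem}

If all primes dividing $N$ split in $K$, choose an ideal $\mathfrak n$ with $\cO_K/\mathfrak n\cong\Z/N\Z$. The \textit{Heegner point} $y_K\in A(K)$ is the image of
\[
\sum_{[\mathfrak a]\in\operatorname{Pic}\cO_K}\bigl((\mathbb{C}/\mathfrak a,\ \mathfrak n^{-1}\mathfrak a/\mathfrak a)-\infty\bigr)\in J_0(N)(K).
\]

\begin{theorem}[Bump--Friedberg--Hoffstein \cite{BFH}, Gross--Zagier \cite{GZ}]\label{BFHthm}
If $r(f)\le1$, there are infinitely many imaginary quadratic fields $K$ in which all primes dividing $2N$ split and for which $y_K$ has infinite order.
\end{theorem}

Ribet \cite{Rib2} proved that $A(\Q^{\mathrm{ab}})_{\mathrm{tors}}$ is finite. We write $n_A$ for its exponent. Cusps are defined over $\Q^{\mathrm{ab}}$, so by the Manin--Drinfeld theorem $n_A\phi$ kills every cuspidal divisor of degree zero, at every level.

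\subsection{Galois Images}\label{images}
The representation $V_g$ is irreducible and odd. If $g$ has no CM, the Zariski closure of its image contains $\mathrm{SL}(V_g)$. If $g$ has CM by the imaginary quadratic field $K$, then $V_g$ is induced from a character of $G_K$. See \cite{Rib1}.

Let $\mathfrak h$ be the derived Lie algebra of the Zariski closure of the image of $G_\Q$ in $\mathrm{GL}(V_g)\times\mathrm{GL}(V_f)$. Its projection to $\mathfrak{sl}(V_g)$ is zero if $g$ has CM and is surjective otherwise, and likewise for $f$. If $g$ has no CM, Goursat's lemma leaves two possibilities. Either $\mathfrak h\supset\mathfrak{sl}(V_g)\times0$, or $\mathfrak h$ is the graph of an isomorphism $\mathfrak{sl}(V_g)\cong\mathfrak{sl}(V_f)$.

For an abelian variety $B$ over a number field $K$, the image of $G_K$ on $T_\ell B$ contains an open group of homotheties \cite{Bog}. These are central, so Sah's lemma gives the following.

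\begin{proposition}\label{sah}
Let $\mathcal M$ be an $\ell$-adic representation of the image of $G_K$ on $T_\ell B$, on which a homothety $a$ acts as multiplication by $a$. Then a class in $H^1(K,\mathcal M)$ is zero if its restriction to the kernel of the action on $T_\ell B$ is zero.
\end{proposition}

\begin{proposition}\label{points}
A point $y\in A(K)$ of infinite order has non-zero Kummer class in $H^1(K,V_f)$.
\end{proposition}
\begin{proof}
Let $F$ be the coefficient field of $f$. The Kummer map on $A(K)\otimes\Qbar_\ell$ is injective and $F$-linear. So $(A(K)\otimes\Q)\otimes_F\Qbar_\ell$ injects into $H^1(K,V_f)$. Since $F$ is a field, $y\otimes1\neq0$.
\end{proof}

\section{Fixed Points of Hecke Operators Composed with Frobenius}\label{fixedsec}
Fix a type $\Omega$ of degree $m$, a prime $p\nmid QMm$ and a place $\fP$ of $\Qbar$ above $p$. For each integer $b$ with $b^2<4pm$, choose a root $\varpi_b\in\fP$ of $Y^2-bY+pm$. The choice is unique if $p\nmid b$.

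\begin{definition}
The divisor $H_\Omega(\varpi_b)$ is the sum of the non-cuspidal points of $X(\Qbar)$ whose elliptic curve has an endomorphism which is of type $\Omega$ away from $p$ and acts on the Lie algebra by $\varpi_b$.
\end{definition}

Such an endomorphism is unique, and it has trace $b$ and degree $pm$. The divisor $H_\Omega(\varpi_b)$ is supported on points with CM by orders of $\Q(\varpi_b)$. It is rational over $\Q(\varpi_b)$, because its defining condition is preserved by every Galois automorphism fixing $\varpi_b$.

The next proof follows the classical method of Deuring and Eichler for counting points on modular curves, but keeps track of the points themselves.

\begin{proposition}\label{fixed}
The non-cuspidal part of $\Fix(Z_\Omega\circ\Fr)$ is the reduction modulo $\fP$ of
\[
\sum_{b^2<4pm}H_\Omega(\varpi_b).
\]
\end{proposition}
\begin{proof}
Away from the cusps, $Z_\Omega\circ\Fr$ is parametrised by triples $(x,x',\varphi)$, where $\varphi:\Fr(x)\to x'$ has degree $m$ and type $\Omega$ away from $p$. On this curve $x$ is an \'etale map and $x'$ has zero differential. So each triple with $x=x'$ contributes to the fixed point divisor with multiplicity one.

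Let $E$ be the elliptic curve of $x$. Composing $\varphi$ with the Frobenius isogeny $E\to E^{(p)}$ identifies these triples with pairs $(x,\pi)$, where $\pi$ is an inseparable endomorphism of $E$ of degree $pm$ and of type $\Omega$ away from $p$. The trace $b$ of $\pi$ satisfies $b^2<4pm$, since $pm$ is not a square.

We claim that $(E,\pi)$ has a lift to characteristic zero on whose Lie algebra $\pi$ acts by $\varpi_b$, and that this lift is unique up to unique isomorphism. By the Serre--Tate theorem it suffices to lift the $p$-divisible group with its action of $R=\Z_p[\pi]$.

If $p\nmid b$, then $R\cong\Z_p\times\Z_p$ and $E$ is ordinary. The idempotents of $R$ split the $p$-divisible group of any lift to which $\pi$ extends. So the canonical lift is the only one. As $\pi$ is inseparable, it acts on the Lie algebra by the root lying in $\fP$.

If $p\mid b$, then $Y^2-bY+pm$ is an Eisenstein polynomial. So $R$ is the ring of integers of a ramified quadratic extension of $\Q_p$, and $E$ is supersingular. Its formal group is a formal $R$-module of height one. By Lubin--Tate theory it has a unique lift as a formal $R$-module for the embedding $\pi\mapsto\varpi_b$; see \cite[\S2]{Gro}. This proves the claim.

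The lifted curve has CM, so it is defined over $\Qbar$. Conversely, every CM curve over $\Qbar$ has good reduction at $\fP$. Reduction identifies prime-to-$p$ Tate modules, so it preserves level structures and types away from $p$. It therefore gives a bijection from the points of $H_\Omega(\varpi_b)$ to the pairs $(x,\pi)$ of trace $b$.
\end{proof}

For a divisor $D$ on $X$, write $\phi(D)$ for $\phi(D-\deg(D)e)$. All the other terms of \eqref{shadow} are cuspidal. So, if also $p\nmid N$, we obtain
\begin{equation}\label{key}
n_A\,\phi\bigl(\Sh(Z_\Omega\circ\Fr)\bigr)=\sum_{b^2<4pm}n_A\,\phi\bigl(H_\Omega(\varpi_b)\bigr)\bmod\fP .
\end{equation}

\begin{corollary}\label{killed}
If $r(f)\ge2$, then $n_A\,\phi(\Sh(Z_\Omega\circ\Fr))=0$ in $A(\F_p)$ for all $p\nmid NQMm$.
\end{corollary}
\begin{proof}
Let $K=\Q(\varpi_b)$. The function $L(f,s)L(f\otimes\chi_K,s)$ vanishes to order at least $2$, and $H_\Omega(\varpi_b)$ is a sum of $G_K$-orbits of points with CM by $K$. By Theorem \ref{YZZthm}, its image is a torsion point of $A(K)$. It is therefore killed by $n_A$.
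\end{proof}

\begin{remark}
For $\Omega=U$ this says that $n_A\sum_{x\in X(\F_p)}\phi(x)=0$ for every $p\nmid NQM$.
\end{remark}

\section{Proof of Theorem \ref{THM1}}\label{proof1}
In this section $r(f)\ge2$. We may assume that both $f$ and $g$ occur in $V$.

\subsection{A Chebotarev Argument}\label{cheb}
Fix $\Omega$ and $\phi:J\to A$, and consider the set of $\sigma\in G_\Q$ for which
\[
n_A\,\phi\,\kappa_\sigma\bigl(t_\Omega\rho(\sigma)\bigr)\in(\sigma-1)T_\ell A .
\]
This set is closed, because $T_\ell A$ is compact. By Proposition \ref{kummer}(2) and Corollary \ref{killed}, it contains all Frobenius elements above all but finitely many primes. By the Chebotarev density theorem it is the whole of $G_\Q$.

Now take $t\in\End(W_g)$ and $\phi\in\Hom_{G_\Q}(V,V_f)$. Define a cocycle with values in $\mathcal M=\Hom(\End(V_g),V_f)$ by
\[
z_\sigma(u)=\phi\,\kappa_\sigma(t\otimes u).
\]
To prove $\kappa_{g,f}=0$ it suffices to show that each such $z$ is a coboundary. Taking linear combinations of the $t_\Omega$ and of the homomorphisms $J\to A$, we get
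\begin{equation}\label{allsigma}
z_\sigma(\rho_g(\sigma))\in(\sigma-1)V_f\qquad\text{for all }\sigma\in G_\Q .
\end{equation}

Let $G_0=\ker\rho$. The restriction of $z$ to $G_0$ is a $G_\Q$-equivariant homomorphism. Let
\[
\cU\subset\mathcal M^\vee=\End(V_g)\otimes V_f^\vee
\]
be the annihilator of its image. This is a $G_\Q$-stable subspace, hence also $\mathfrak h$-stable. By Proposition \ref{sah}, it is enough to prove that $\cU=\mathcal M^\vee$.

\begin{proposition}\label{vectors}
If $\sigma\in G_\Q$ fixes $v\in V_f^\vee$, then $\rho_g(\sigma)\otimes v\in\cU$.
\end{proposition}
\begin{proof}
For $\tau\in G_0$ we have $z_{\tau\sigma}=z_\tau+z_\sigma$, and $\tau\sigma$ acts as $\sigma$ on $V_g$ and $V_f$. Subtracting \eqref{allsigma} for $\sigma$ from \eqref{allsigma} for $\tau\sigma$ gives $z_\tau(\rho_g(\sigma))\in(\sigma-1)V_f$. The functional $v$ vanishes on this subspace.
\end{proof}

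Taking $\sigma=1$ shows that $1\otimes V_f^\vee\subset\cU$. Next, let $\iota$ be complex conjugation, and let $v\in V_f^\vee$ be a non-zero vector fixed by $\iota$. Then
\[
\theta:=\rho_g(\iota)\otimes v\in\cU ,
\]
and $\rho_g(\iota)$ is invertible of trace zero.

\subsection{Forms $g$ without Complex Multiplication}
We show that $\theta$ generates $\ad V_g\otimes V_f^\vee$.

Suppose first that $\mathfrak h\supset\mathfrak{sl}(V_g)\times0$. Then every $\mathfrak h$-stable subspace of $\ad V_g\otimes V_f^\vee$ has the form $\ad V_g\otimes V'$. Since $V_f$ is irreducible, $\ad V_g\otimes V_f^\vee$ is irreducible under $G_\Q$, and we are done.

Otherwise $\mathfrak h\cong\mathfrak{sl}_2$ is a graph, and we may identify $V_f^\vee$ with $V_g$ as $\mathfrak h$-modules. Then
\[
\ad V_g\otimes V_g\cong\Sym^2V_g\otimes V_g\cong\Sym^3V_g\oplus V_g .
\]
The first projection is multiplication of binary forms, which is non-zero on every non-zero pure tensor. The second is $u\otimes v\mapsto uv$, which is non-zero on $\theta$ because $\rho_g(\iota)$ is invertible. The two summands are irreducible and non-isomorphic, so $\theta$ generates their sum.

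In both cases $\cU=\mathcal M^\vee$.

\subsection{Forms $g$ with Complex Multiplication}
Let $K$ be the CM field of $g$. In a basis of eigenvectors for $G_K$, write $\End(V_g)=\mathcal D\oplus\mathcal I$ for the decomposition into diagonal and antidiagonal matrices. Since $\iota\notin G_K$, we have $\rho_g(\iota)=u_++u_-$, where $u_+$ and $u_-$ span the two $G_K$-stable lines of $\mathcal I$. These lines have Hodge--Tate weights $1$ and $-1$ at our fixed place above $\ell$. In particular $\mathcal I$ is irreducible.

\begin{proposition}
We have $\mathcal I\otimes V_f^\vee\subset\cU$.
\end{proposition}
\begin{proof}
If $f$ has no CM, then $\mathfrak h=0\times\mathfrak{sl}(V_f)$. So $\mathcal I\otimes V_f^\vee$ is irreducible, and it contains $\theta$.

If $f$ has CM, then $V_f^\vee$ is a sum of two lines which are stable under an open subgroup and are exchanged by $\iota$. Hence $v=v_++v_-$ with both components non-zero. The Hodge--Tate weights of these two lines differ by $1$. So an open subgroup acts on the four vectors $u_\pm\otimes v_\pm$ by characters with four distinct weights. Their sum $\theta$ lies in $\cU$, so each of them does.
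\end{proof}

It remains to show that $\mathcal D\otimes V_f^\vee\subset\cU$. Call the prime $\ell$, with its chosen embedding, \textit{convenient} if $\ell\nmid QM$, if $\ell$ splits in $K$, and if $a_\ell(f)\in\cO^\times$.

Suppose that $\ell$ is convenient. Then both $f$ and $g$ are ordinary at $\ell$. Take $\sigma$ in an inertia group at $\ell$ on which the cyclotomic character has value $a\ne1$. Then $\sigma\in G_K$, and it has eigenvalues $1$ and $a$ on both $V_f$ and $V_g$. Proposition \ref{vectors} gives a vector of $\cU$ lying in $\mathcal D\otimes V_f^\vee$ but not in $1\otimes V_f^\vee$. The quotient of these two spaces is the irreducible representation $\chi_K\otimes V_f^\vee$. This proves the theorem for convenient $\ell$.

Convenient primes exist. By Chebotarev, infinitely many primes $q$ split in $K$ and have $a_q(f)\neq0$. Take such a $q\ge5$, prime to $QM$ and unramified in the coefficient field of $f$. If $a_q(f)$ were a non-unit at every place above $q$, then $a_q(f)/q$ would be a non-zero algebraic integer with all absolute values at most $2/\sqrt q<1$. So $q$ is convenient for some embedding.

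Finally let $\ell$ be arbitrary. Let $u\in\End(J_K)$ commute with the usual Hecke operators at primes not dividing $QM$, and vanish on the isogeny factors of $J$ not attached to the conjugates of $g$. It is induced by a correspondence $Z$ over $K$. All conjugates $g'$ of $g$ have CM by $K$, so the $q$-adic classes $\kappa_{g',f}$ vanish for a convenient prime $q$. By Propositions \ref{kummer}(1) and \ref{points}, applied at $q$, the image of $\Sh(Z)$ under every homomorphism $J\to A$ is torsion.

Now apply Proposition \ref{kummer}(1) at $\ell$. It shows that $\sigma\mapsto\phi\,\kappa_\sigma(u)$ is a coboundary on $G_K$ with values in $V_f$, and so vanishes on $G_0\subset G_K$. By Faltings' theorem \cite{Fal}, the $\Qbar_\ell$-span of these $u$ contains $\End_{G_K}(V[g])=\End(W_g)\otimes\mathcal D$. Hence $\mathcal D\otimes V_f^\vee\subset\cU$. This completes the proof of Theorem \ref{THM1}. \qed

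\section{Proof of Theorem \ref{THM2}}\label{proof2}
We work on $X=X(N,M)$, and $\phi$ denotes the composite $J\to J_0(N)\to A$. We take $e$ to be the image of the base point of $X_1(NM)$. The cycle $\Gamma$ of $X_1(NM)$ pushes forward to a positive multiple of that of $X$, so it is enough to prove non-vanishing on $X$.

Given a place $\fP$ above $p\nmid\ell N$ with Frobenius element $\sigma$, and a point $y\in A(\F_p)$, we write $[y]\in\Lambda/(\sigma-1)\Lambda$ for the image of its Kummer class.

\subsection{A Bound Independent of the Level}
If a class vanishes, its Frobenius shadows have bounded order. We will choose $p$ before $M$, so we need a bound which does not depend on $M$. Let $\mathfrak I\subset\End(J)\otimes\cO$ be the ideal of elements which act as zero on $V[g]$ for every $g$ with $\kappa_{g,f}\ne0$.

\begin{proposition}\label{uniform}
There is an integer $\nu\ge1$, depending only on $V_f$, such that
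\[
\nu\,\phi\,\kappa_\sigma(t\rho(\sigma))\in(\sigma-1)\Lambda\qquad\text{for all }t\in\mathfrak I\text{ and }\sigma\in G_\Q .
\]
\end{proposition}
\begin{proof}
Put $d(\sigma)=\det(\sigma-1\mid V_f)$. The image of $G_\Q$ on $V_f$ contains infinitely many homotheties. So for each $\sigma$ there is a $\tau$ with $d(\tau\sigma)d(\tau^2\sigma)\ne0$. The same $\tau$ gives the same valuation on a neighbourhood of $\sigma$. By compactness there is a power $\nu$ of $\ell$ such that, for every $\sigma$, some $\tau$ has $d(\tau\sigma)d(\tau^2\sigma)$ dividing $\nu$.

Let $\mathcal R$ be the sum of the spaces $\End(V[g])$ with $\kappa_{g,f}=0$. The restriction of $\phi\kappa$ to $\mathcal R$ is the coboundary of a linear map $\beta:\mathcal R\to V_f$. For $t\in\mathfrak I$, the element $t\rho(\sigma)$ lies in $\mathcal R$ and commutes with $\rho(\sigma)$. Hence
\begin{equation}\label{cobound}
\phi\,\kappa_\sigma(t\rho(\sigma))=(\sigma-1)\,\beta(t\rho(\sigma)).
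\end{equation}
The left side lies in $\Lambda$, because $\kappa$ is integral. Therefore $d(\sigma)\beta(t\rho(\sigma))\in\Lambda$ for all $\sigma$ and all $t\in\mathfrak I$.

Every $\tau\in G_\Q$ satisfies a relation $\rho(\tau)^2-\alpha\rho(\tau)+\delta=0$, with $\alpha,\delta\in\End(J)\otimes\Z_\ell$ and $\delta$ a unit. For Frobenius elements this is the Eichler--Shimura relation, and the general case follows by Chebotarev and compactness. Thus
\[
t\rho(\sigma)=t\delta^{-1}\alpha\,\rho(\tau\sigma)-t\delta^{-1}\rho(\tau^2\sigma),
\]
and both $t\delta^{-1}\alpha$ and $t\delta^{-1}$ lie in $\mathfrak I$. Choosing $\tau$ as in the first paragraph gives $\nu\beta(t\rho(\sigma))\in\Lambda$. Now use \eqref{cobound}.
\end{proof}

\subsection{Isolating a Heegner Point}
Fix an integer $k\ge0$ and a field $K$ as in Theorem \ref{BFHthm}, with discriminant $D_K$. Since $2$ splits, $D_K$ is odd and $\cO_K^\times=\{\pm1\}$.

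\begin{proposition}\label{prime}
There is a prime $p\nmid\ell N$, split in $K$, and a place $\fP$ above it, such that the reduction of $y_K$ satisfies $\nu n_A\ell^k[y_K]\ne0$.
\end{proposition}
\begin{proof}
Let $\xi:G_K\to\Lambda$ be a Kummer cocycle of $\nu n_A\ell^ky_K$. By Propositions \ref{points} and \ref{sah}, some $\tau\in G_K$ acts trivially on $T_\ell A$ and has $\xi_\tau\neq0$. Choose $n$ with $\xi_\tau\notin\ell^n\Lambda$. By Chebotarev, there are primes of degree one of $K$, not dividing $\ell ND_K$, with a Frobenius element $\sigma$ so close to $\tau$ that $(\sigma-1)\Lambda\subset\ell^n\Lambda$ and $\xi_\sigma\equiv\xi_\tau\pmod{\ell^n\Lambda}$. Then $\xi_\sigma\notin(\sigma-1)\Lambda$.
\end{proof}

Fix such $p$ and $\fP$, and let $\mathfrak p$ be the prime of $K$ below $\fP$. Since $\Z\to\cO_K/\mathfrak n\mathfrak p^2$ is surjective, there is an odd integer $b$ such that
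\[
\varpi=\tfrac12\bigl(b+\sqrt{D_K}\bigr)\in\mathfrak n\mathfrak p,\qquad\varpi\notin\mathfrak p^2 .
\]
Then $\Z[\varpi]=\cO_K$, so $\cO_K/\varpi$ is cyclic and $\varpi\notin\overline{\mathfrak p}$. Hence $\varpi$ has norm $pm$ with $N\mid m$ and $p\nmid m$, and $\varpi=\varpi_b$ in the notation of Section \ref{fixedsec}. All of these choices are independent of $M$.

Now let $M$ be a prime such that
\begin{equation}\label{Mcond}
M>4pm,\qquad M\text{ splits in }K,\qquad M\not\equiv1\pmod{\ell^{k+1}} .
\end{equation}
For $d\in(\Z/M\Z)^\times$, let $\Omega_d$ be the type consisting of isogenies $\varphi:(E,C,P)\to(E',C',P')$ of degree $m$ with
\[
\varphi(C)=0\quad\text{and}\quad\varphi(P)=dP' .
\]
Write $t_d=t_{\Omega_d}$. Then $t_{dd'}=\langle d'\rangle^{-1}t_d$, where $\langle d'\rangle$ is the diamond operator. No condition is imposed on $C'$, so the image of $t_d$ lies in the pullback of $J_1(M)$. Thus $t_d$ is zero on $V[g]$ unless $g$ is a newform for $\Gamma_1(M)$. Put
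\[
s(d)=\nu n_A\bigl[\phi(\Sh(Z_{\Omega_d}\circ\Fr))\bigr]\in\Lambda/(\sigma-1)\Lambda .
\]

\begin{proposition}\label{support}
The support $\Sigma$ of $s$ is non-empty and has at most $10\sqrt{pm}$ elements.
\end{proposition}
\begin{proof}
We use \eqref{key}. If $H_{\Omega_d}(\varpi_{b'})\neq0$, then $d$ is an eigenvalue of $\varpi_{b'}$ on the $M$-torsion of an elliptic curve, so
\begin{equation}\label{eigen}
d^2-b'd+pm\equiv0\pmod M .
\end{equation}
There are at most $4\sqrt{pm}+1$ values of $b'$, and each allows at most two values of $d$. This gives the upper bound.

Since $M$ splits in $K$, the polynomial $Y^2-bY+pm$ has two distinct non-zero roots modulo $M$. Let $d_0$ be one of them. For $d=d_0$, the congruence \eqref{eigen} forces $b'\equiv b\pmod M$. As $|b-b'|<4\sqrt{pm}<M$, we get $b'=b$.

The points of $H_{\Omega_{d_0}}(\varpi)$ are the triples $(E,C,P)$ with $E=\mathbb{C}/\mathfrak a$ for an ideal $\mathfrak a$ of $\cO_K$, with $\varpi C=0$, and with $\varpi P=d_0P$. The kernel of $\varpi$ is cyclic, so $C=\mathfrak n^{-1}\mathfrak a/\mathfrak a$. There are $M-1$ choices of $P$, which give $(M-1)/2$ points of $X$. Therefore
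\[
s(d_0)=\nu n_A\,\tfrac{M-1}{2}\,[y_K].
\]
This is non-zero by Proposition \ref{prime}, because $\ell^{k+1}\nmid M-1$.
\end{proof}

\subsection{Counting Newforms}
Choose a maximal set $\{d_1,\dots,d_n\}\subset(\Z/M\Z)^\times$ such that $d_0d_i/d_j\notin\Sigma$ whenever $i\neq j$. Each $d_j$ excludes at most $2|\Sigma|$ elements, itself included. So
\[
n\ge\frac{M-1}{20\sqrt{pm}} .
\]

Suppose that fewer than $n$ newforms $g$ for $\Gamma_1(M)$ have $\kappa_{g,f}\neq0$. The diamond operators act on each $V[g]$ by scalars. So there are $a_1,\dots,a_n\in\Qbar_\ell$, not all zero, such that $\sum_ia_i\langle d_i\rangle^{-1}$ kills $V[g]$ for all these $g$. After scaling, all $a_i$ lie in $\cO$ and $a_j=1$ for some $j$. Then
\[
t=\sum_ia_i\,t_{d_0d_i/d_j}=\Bigl(\sum_ia_i\langle d_i\rangle^{-1}\Bigr)t_{d_0/d_j}
\]
lies in $\mathfrak I$. By Propositions \ref{uniform} and \ref{kummer}(2),
\[
0=\sum_ia_i\,s(d_0d_i/d_j)=s(d_0).
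\]
This contradicts the proof of Proposition \ref{support}. Hence, for every prime $M$ satisfying \eqref{Mcond}, at least $(M-1)/(20\sqrt{pm})$ newforms $g$ for $\Gamma_1(M)$ have $\kappa_{g,f}\ne0$.

Finally, choose $h$ and $k$ with $1/h+\ell^{-k}\le\varepsilon$, and apply this to $h$ distinct fields from Theorem \ref{BFHthm}. Their compositum has degree greater than $h$, so the primes which split in none of them have density at most $1/h$. The primes congruent to $1$ modulo $\ell^{k+1}$ have density at most $\ell^{-k}$. All but finitely many of the remaining primes satisfy \eqref{Mcond} for one of the $h$ fields. This completes the proof of Theorem \ref{THM2}. \qed

\section{Hecke Components in the Griffiths Group}\label{griff}
Choose $\Qbar$-linear combinations of Hecke correspondences which act on $V$ as the projectors onto $V[g]$, $V[g^*]$ and $V[f]$. The $(g,g^*,f)$-component $\Gamma_{g,f}$ is the image of $\Gamma$ under their product. Its Abel--Jacobi class is $\kappa_{g,f}$.

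\begin{proposition}\label{level}
Let $g$ be a newform for $\Gamma_1(M)$, where $M\nmid N$ is prime. Let $B$ be an abelian variety over a number field $K$. Then every $G_K$-equivariant map $T_\ell B\otimes\Qbar_\ell\to\ad V_g\otimes V_f$ is zero.
\end{proposition}
\begin{proof}
A CM newform of prime level would come from a Hecke character of conductor $1$ sending each principal ideal $(a)$ to $a$. This is impossible, as $a=-1$ shows. So $g$ has no CM.

If $\mathfrak h$ were a graph, then $\ad V_g\cong\ad V_f$, and $g$ would be a twist of $f$ by a Dirichlet character. The twist of $f$ by the prime-to-$M$ part of this character would then be a cusp form of weight $2$ and level $1$. No such form exists.

By \S\ref{images}, it follows that $\mathfrak h\supset\mathfrak{sl}(V_g)\times0$. So every non-zero $G_K$-stable subspace of $\ad V_g\otimes V_f$ has the form $\ad V_g\otimes V'$, and has at least three distinct Hodge--Tate weights. The Tate module of $B$ has only two.
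\end{proof}

\begin{proof}[Proof of Theorem \ref{THM3}]
Since $L(f,1)\neq0$, the group $A(\Q)$ is finite by Kolyvagin--Logachev \cite{KL}. So the image in $A$ of every shadow $\Sh(Z_\Omega)$ is torsion. By Proposition \ref{kummer}(1), the restriction of $\kappa_{g,f}$ to $\End(W_g)\otimes1$ is zero. As $\kappa_{g,f}\neq0$, it has a non-zero projection to some copy of $H^1(\Q,\ad V_g\otimes V_f)$. This projection remains non-zero over every number field.

Suppose that $\Gamma_{g,f}$ were a $\Qbar$-linear combination of algebraically trivial cycles. Over some number field $K$, its class would then be the image of a class in $H^1(K,T_\ell B\otimes\Qbar_\ell)$ under a $G_K$-equivariant map, with $B$ a product of Jacobians. This contradicts Proposition \ref{level}.
\end{proof}

\end{document}
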